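\documentclass[12pt]{report}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\E{\mathcal E}
\newcommand\W{\mathcal W}
\newcommand\HH{\mathcal H}
\newcommand\g{\mathfrak g}
\newcommand\p{\partial}
\newcommand\bp{\bar\partial}
\newcommand\ve{\varepsilon}
\newcommand\vp{\varphi}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}
\newtheorem{ex}{Example}
\theoremstyle{remark}
\newtheorem{rk}{Remark}
\counterwithout{equation}{chapter}

\begin{document}

\title{\bf From formal to local pseudoholomorphic mappings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Nijenhuis tensors and their derivatives obstruct the construction of
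formal pseudoholomorphic mappings between almost complex manifolds. We show
that, once these obstructions have been absorbed into a formally integrable
equation, every finite jet of a formal solution is the jet of a smooth
pseudoholomorphic mapping. This holds for arbitrary $C^\infty$ structures over
an open dense subset of the source, and over the whole source if its structure
is integrable, locally homogeneous or real analytic. The main tool is a
Cartan--K\"ahler theorem in the smooth category for equations with complex
symbol.

As a consequence, two almost complex structures that are formally equivalent
at corresponding points are locally equivalent on an open dense set. A
polynomial example shows that they need not be so everywhere. We also construct
a formally integrable elliptic system without local solutions, so that
``complex symbol'' cannot be weakened to ``elliptic symbol''.
\end{abstract}

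\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\chapter*{Introduction}
\addcontentsline{toc}{chapter}{Introduction}

Consider two almost complex manifolds $(L^{2l},j_L)$ and $(M^{2m},j_M)$. A
mapping $u:L\to M$ is pseudoholomorphic (PH) when it solves the
Cauchy--Riemann equation $j_M\circ du=du\circ j_L$. All data are of class
$C^\infty$ unless analyticity is mentioned. For $l=1$ the equation is determined
and has many local solutions \cite{NW}. For $l>1$ it is overdetermined, and
nontrivial solutions are exceptional \cite{K2}.

The formal obstructions were described by Kruglikov. By
\cite[Theorem~3]{K1}, a pseudoholomorphic $(k-1)$-jet extends to a
pseudoholomorphic $k$-jet as soon as it conjugates the Nijenhuis tensors to the
corresponding order. Adjoining these relations and their consequences, one
arrives in the regular case at a formally integrable subequation of the
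Cauchy--Riemann equation. What this produces is power series. For vanishing
Nijenhuis tensors it is the formal part of the Newlander--Nirenberg theorem
\cite{NN}.

The passage from series to mappings is known for analytic equations, by the
Cartan--K\"ahler theorem \cite{BCG,G}, and for equations of finite type, by the
Frobenius theorem. Pseudoholomorphic functions are treated by Nirenberg's complex
Frobenius theorem \cite{Ni}, and equivalence with a transitive analytic model by
Malgrange's theorem on elliptic Lie equations \cite{Ma}. Equations having the full
Cauchy--Riemann symbol are studied in \cite{Mc}, and linear elliptic systems
satisfying the $\delta$-estimate in \cite{Mk}. These results do not cover a general
smooth pair $j_L,j_M$, for which the equation may be at once nonlinear,
nonanalytic, intransitive and of infinite type. For instance, the count of
symmetries in \cite{K3} is understood formally or in the analytic category. For
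arbitrary smooth equations formal integrability does not imply solvability
\cite{Le}.

In this paper we prove that for pseudoholomorphic mappings it does. Every jet
belonging to a formally integrable subequation of the Cauchy--Riemann equation is
the jet of a smooth PH-mapping, provided its source lies in a certain open dense
subset of $L$. This subset depends on $j_L$ only. It is all of $L$ if $j_L$ is
integrable, locally homogeneous or real analytic. Nothing is assumed about $j_M$,
the rank of the mapping, or the characteristic variety. We do not know whether
the statement holds at the remaining points of $L$.

The paper is arranged as follows. In chapter~1 we state the existence theorem
(theorem~\ref{main}) and reduce it to a smooth Cartan--K\"ahler theorem for
equations with complex symbol over a complex manifold (theorem~\ref{CK}).

Chapter~2 contains the analysis. We use the weighted $L^2$ method of H\"ormander
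\cite{H1} on the domain $\sum|z_i|<t$. The corners of this domain give an
estimate that survives small perturbations of the holomorphic part of the symbol,
whatever the multiplicities of the characteristics. In chapter~3 we finish the
proof by a Newton iteration on shrinking domains, in the manner of Webster's
proof of the Newlander--Nirenberg theorem \cite{W}.

In chapter~4 we turn to the equivalence problem, which \cite{K1} treats by formal
normal forms. With no regularity hypothesis, we prove that formal equivalence at
corresponding points implies smooth equivalence on an open dense set
(theorem~\ref{equiv}). An example shows that the exceptional set can be nonempty
even for polynomial structures.

One might expect theorem~\ref{CK} to hold for all elliptic equations. For linear
systems this is the local solvability conjecture associated with the name of
Spencer, see \cite{S}. In the appendix we give a counterexample; we know of no
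earlier one. The appendix is independent of chapters~2--4.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\chapter{Formal integrability and local pseudoholomorphic mappings}

We write $[u]^k_x$ for the $k$-jet of $u$ at $x$. As in \cite{K1}, the set
$J^k_{PH}\subset J^k(L,M)$ consists of the jets for which
$j_M\circ du-du\circ j_L$ vanishes at $x$ with all derivatives of order $<k$.

An \emph{equation} of order $k\ge1$ is a submanifold $\E_k\subset J^k(L,M)$ whose
projection to $L$ is a submersion. Its \emph{symbol} is
$\g_k=T\E_k\cap(S^kT^*L\otimes TM)$. Its \emph{prolongation} $\E_{k+1}$ consists
of the jets $[u]^{k+1}_x$ such that $[u]^k_x\in\E_k$ and the section $[u]^k$ is
tangent to $\E_k$ at $x$. For a subspace $\gamma\subset S^kT^*\otimes V$ we put
\[
\gamma^{(1)}=\{q\in S^{k+1}T^*\otimes V\mid q(\xi,\cdot)\in\gamma
\text{ for all }\xi\in T\}.
\]

\begin{dfn}
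The equation $\E_k$ is \emph{formally integrable} if its successive prolongations
form smooth affine bundles $\E_{r+1}\to\E_r$ for all $r\ge k$. These bundles are
modelled on $\g_{r+1}=\g_r^{(1)}$.
\end{dfn}

Given a basis $e_1,\dots,e_n$ of $T$, let $\gamma_{[i]}\subset\gamma$ consist of
the tensors whose contractions with $e_1,\dots,e_i$ vanish. Contraction with $e_i$
maps $(\gamma^{(1)})_{[i-1]}$ to $\gamma_{[i-1]}$, with kernel
$(\gamma^{(1)})_{[i]}$. This gives Cartan's inequality
\begin{equation}\label{cartan}
\dim\gamma^{(1)}\le\sum_{i=0}^{n-1}\dim\gamma_{[i]},
\end{equation}
with equality exactly when all these contractions are onto. If equality holds for
some basis, $\gamma$ is called \emph{involutive}. We use two classical facts, see
\cite[chapters VIII, IX]{BCG} and \cite{G}.

\begin{itemize}
\item[(A)] Over $\R$ or $\C$, let $\gamma_r\subset S^rT^*\otimes V$ satisfy
$\gamma_{r+1}\subset\gamma_r^{(1)}$. Then for all large $r$ the space $\gamma_r$
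is involutive and $\gamma_{r+1}=\gamma_r^{(1)}$.
\item[(B)] If $\E_{k+1}\to\E_k$ is onto, $\g_k^{(1)}$ has constant dimension, and
$\g_k$ is involutive at every point, then $\E_k$ is formally integrable.
\end{itemize}

Let $\W_x\subset T_xL\otimes\C$ be spanned by the values at $x$ of the local
vector fields of type $(0,1)$ and of all their iterated brackets. The first
brackets add to $T^{0,1}_xL$ the image of the Nijenhuis tensor.

\begin{dfn}
A point of $L$ is \emph{ordinary} if it lies in a smooth chart $z:U\to\C^l$ such
that $\p/\p\bar z_1,\dots,\p/\p\bar z_l\in\W_x$ for all $x\in U$. The chart need
not be pseudoholomorphic.
\end{dfn}

\begin{prop}\label{ord}
A point is ordinary if $\dim\W_x$ is constant near it, or if $j_L$ is real
analytic near it. The ordinary points form an open dense set.
\end{prop}

\begin{proof}
In the first case $\W$ is an involutive subbundle with
$\W+\overline\W=TL\otimes\C$. By Nirenberg's theorem \cite{Ni}, such a bundle is
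spanned by the fields $\p/\p\bar z_i$ and $\p/\p t_k$ in suitable coordinates
$(z,t)\in\C^d\times\R^{2l-2d}$. It remains to combine the $t_k$ in pairs. The
function $\dim\W_x$ is lower semicontinuous, hence locally constant on an open
dense set. This proves the last assertion.

In the analytic case we argue as in Nagano's theorem \cite{Na}. Take analytic
coordinates $\zeta$ in which $T^{0,1}L$ is spanned by
$Y_k=\p/\p\bar\zeta_k+\sum_i\mu^i_k\,\p/\p\zeta_i$ with $\mu(0)=0$. Regard $\zeta$
and $\bar\zeta$ as independent, so that the $Y_k$ become holomorphic fields near
$0\in\C^{2l}$. For small $c\in\C^l$ put $Y=\sum c_kY_k$ and
$F(z,c)=\exp(Y)(z,0)$. Then $dF_0$ is the identity, and
\[
\frac{\p F}{\p c_k}=\int_0^1\exp(tY)_*Y_k\,dt
=\sum_{i\ge0}\frac{(-1)^i}{(i+1)!}(\operatorname{ad}Y)^iY_k
\qquad\text{at }F(z,c).
\]
So the level sets of the first component $z$ of $F^{-1}$ are tangent to the span
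of the brackets. The restriction of $z$ to $L$ is the required chart.
\end{proof}

\begin{theorem}\label{main}
Let $j_L$ and $j_M$ be smooth almost complex structures, and let
$\E_k\subset J^k_{PH}$ be a formally integrable equation. Then every element of
$\E_r$, $r\ge k$, lying over an ordinary point of $L$ is the $r$-jet of a smooth
local pseudoholomorphic mapping that solves $\E_k$.
\end{theorem}

By (B), the hypothesis can be checked with one prolongation.

\begin{cor}
Let an equation $\E_k\subset J^k_{PH}$ satisfy the three conditions in {\rm(B)}.
Then the jets of local PH-mappings contain an open dense subset of $\E_k$. They
contain all of $\E_k$ if $j_L$ is integrable, locally homogeneous or real
analytic. \qed
\end{cor}

We deduce theorem~\ref{main} from the following statement, which is proved in
chapters~2 and~3. In it the equation need not consist of pseudoholomorphic jets.

\begin{theorem}\label{CK}
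Let $L$ be a complex manifold and $M$ an almost complex manifold. Let
$\E_k\subset J^k(L,M)$ be a smooth formally integrable equation whose symbol
consists of complex multilinear maps. Then every element of $\E_r$, $r\ge k$, is
the $r$-jet of a smooth local solution.
\end{theorem}

\emph{The first order form.} The following reduction serves both theorems. In
either case $\g_k$ consists of complex multilinear maps. (For
$\E_k\subset J^k_{PH}$, linearize the defining relations and use symmetry.) Then
$\g_r$ is a complex vector bundle for $r>k$, because
$j_Mq(\xi,\cdot)=q(j_L\xi,\cdot)\in\g_{r-1}$ for $q\in\g_r$.

Fix $r>k$. Choose local coordinates $(x,y,w)$ on $\E_r$ such that $x$ are
coordinates on $L$, $(x,y)$ are coordinates on $\E_{r-1}$, and $w$ are complex
affine coordinates on the fibres of $\E_r\to\E_{r-1}$. If the number of the $y$'s
is odd, add an unknown $y_0$ with the equation $dy_0=0$. Regard $u=(y,w)$ as a
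point of $\C^s$. The affine bundle $\E_{r+1}\subset J^1(\E_r)$ becomes a system
\begin{equation}\label{first}
du-A(x,u)\in\g(x,u).
\end{equation}
Here $A(x,u):T_xL\to\C^s$ is real linear, and $\g=\g_{r+1}$ is a complex
subbundle of $\Hom_\C(TL,\C^s)$. A solution of \eqref{first} gives a section of
$\E_r$ tangent to the Cartan distribution, that is, the $r$-jet of a solution of
$\E_k$. Formal integrability gives two properties.
\begin{itemize}
\item[(I)] The dimension of $\g^{(1)}=\g_{r+2}$ is constant.
\item[(II)] Every 1-jet at $x$ satisfying \eqref{first} is the jet of a mapping
that satisfies \eqref{first} with an error $O(|x'-x|^2)$.
\end{itemize}

\begin{proof}[Proof of theorem~\ref{main}]
Take $r=k+1$. Extend real linear maps $T_xL\to\C^s$ complex linearly to
$T_xL\otimes\C$. Say that a complex vector field $Y$ on $L$ \emph{annihilates}
$\g$ if $p(Y_x)=0$ for all $(x,u)$ and all $p\in\g(x,u)$. Fields of type $(0,1)$
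do so.

\begin{lem}\label{bracket}
If $Y_1$ and $Y_2$ annihilate $\g$, then so does $[Y_1,Y_2]$.
\end{lem}

\begin{proof}[Proof of lemma~\ref{bracket}]
We separate linear from antilinear terms, as in the proof of
\cite[Theorem~1]{K3}. Put $A_i(x,u)=A(x,u)(Y_i)$. Let $p\in A+\g$, and let $u$ be
a mapping given by (II) with $du_x=p$. Then $Y_iu-A_i$ vanishes at $x$ together
with its first derivatives. Cross differentiation gives
\[
p([Y_1,Y_2])=F(x,u)+\frac{\p A_2}{\p\bar u}\,\overline{p(\bar Y_1)}
-\frac{\p A_1}{\p\bar u}\,\overline{p(\bar Y_2)},
\]
where $F$ does not depend on $p$. Taking differences, we get the same identity
without $F$ for all $p\in\g$. On the complex space $\g$ its left side is linear
and its right side is antilinear. So both vanish.
\end{proof}

Thus $\W$ annihilates $\g_{k+2}$. In a chart $z$ at an ordinary point, the fields
$\p/\p\bar z_i$ therefore annihilate $\g_{k+2}$. This means that $\g_{k+2}$
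consists of maps that are multilinear for the integrable complex structure of the
chart. Apply theorem~\ref{CK} to $\E_{k+2}$ with this structure on the source.
The solutions obtained solve $\E_k\subset J^k_{PH}$, so they are
pseudoholomorphic for $j_L$ and $j_M$. Jets of order $k$ or $k+1$ are first
lifted to $\E_{k+2}$.
\end{proof}

\begin{rk}
If both Nijenhuis tensors vanish, then $J^1_{PH}$ is formally integrable by
\cite[Theorem~3]{K1}, and theorem~\ref{main} reduces to the Newlander--Nirenberg
theorem. This is not a new proof of that theorem, which enters through
proposition~\ref{ord}.
\end{rk}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\chapter{A weighted estimate for the linearized equation}

\section{The linear problem}

Fix $n$, $s$ and integers $0\le c(a)\le n$ for $a=1,\dots,s$. In this chapter the
constants $C$, $N$, and those implied by $O(\cdot)$, depend on these data only.
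They may change from line to line. On $\C^n$ we write $\p_i=\p/\p z_i$,
$\bp_i=\p/\p\bar z_i$, and
\[
\rho(z)=|z_1|+\dots+|z_n|,\qquad\Omega_t=\{\rho<t\}.
\]
The norm of the H\"older space $C^{k,1/2}(\overline\Omega_t)$ is denoted by
$|\cdot|_{k,t}$.

Let $W$ be the space of complex arrays $(g^a_i)$ with $c(a)<i\le n$. Define
constant coefficient operators $P_0=\sum\ell_0^i\p_i$ on $\C^s$-valued functions
and $K_0=\sum\kappa_0^i\p_i$ on $W$-valued functions by
\[
(P_0v)^a_i=\p_iv^a\quad(c(a)<i),\qquad
(K_0g)^a_{ik}=\p_ig^a_k-\p_kg^a_i\quad(c(a)<i<k).
\]

\begin{dfn}
An \emph{$\ve$-pair} on $\Omega_t$ is a pair of operators
\begin{align*}
D^0v&=\bigl((\bp_kv)_k,\ Pv\bigr)+B^0v,\\
D^1(f,g)&=\bigl((\bp_if_k-\bp_kf_i)_{i<k},\ (\bp_kg-Pf_k)_k,\ Kg\bigr)+B^1(f,g).
\end{align*}
Here $v,f_1,\dots,f_n$ take values in $\C^s$ and $g$ in $W$. The operators
$P=\sum\ell^i\p_i$ and $K=\sum\kappa^i\p_i$ have complex matrix coefficients, the
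operators $B^0,B^1$ are real linear of order zero, and
\[
|\ell-\ell_0|_{2,t},\quad|\kappa-\kappa_0|_{2,t},\quad
|B^0|_{1,t},\quad|B^1|_{1,t}\ \le\ \ve.
\]
\end{dfn}

\begin{prop}\label{linear}
There is $\ve>0$ with the following property. Let $1\le t\le2$ and
$0<\eta\le1$. Let $(D^0,D^1)$ be an $\ve$-pair on $\Omega_t$ such that $D^1D^0$
is a first order operator whose coefficients have norm
$|\cdot|_{0,t}\le\ve\eta$. Then for every $h\in C^{1,1/2}(\overline\Omega_t)$ with
$D^1h=0$ there is $v$ such that $v(0)=0$ and, for $0<\delta\le\frac12$,
\[
|v|_{2,t-\delta}\le C\delta^{-N}|h|_{1,t},\qquad
|D^0v-h|_{1,t-\delta}\le C\delta^{-N}\eta\,|h|_{1,t}.
\]
\end{prop}

The proof occupies the rest of the chapter.

\section{The weight}

Let $1\le t\le2$. For the function $\vp$ constructed below, $(\cdot,\cdot)$ and
$\|\cdot\|$ denote the Hermitian product and the norm of
$L^2(\Omega_t,e^{-\vp})$, and $\Hess$ denotes the real Hessian.

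\begin{lem}\label{weight}
There are smooth functions $\tau\ge50$ and $\vp$ on $\Omega_t$ with the following
properties, in which $\sigma_i=(1+\tau^2|z_i|^2)^{1/2}$.
\begin{itemize}
\item[\rm(i)] $100\le\tau(t-\rho)\le n+100$ and $\vp=(n+100)\log\tau+O(1)$. Also
$|\nabla\vp|+|\nabla\log\tau|\le C\tau$, $|\Hess\vp|\le C\tau^2$ and
$|\Hess\log\tau|\le C\tau^3$.
\item[\rm(ii)] $\Hess\vp\ge\sum_i(2+\tau^2\sigma_i^{-3})|dz_i|^2
+100\,(d\log\tau)^2$.
\item[\rm(iii)] For $w\in C_c^\infty(\Omega_t)$ and each $i$,
\begin{align}
\|\tau w\|^2&\le C\bigl(\|\p_iw\|^2+\|\bp_iw\|^2
+\|\tau\sigma_i^{-3/2}w\|^2\bigr),\label{poinc}\\
\|\nabla w\|&\le C\bigl(\|\bp w\|+\|\tau w\|\bigr).\label{grad}
\end{align}
\end{itemize}
\end{lem}

\begin{proof}
For $z\in\Omega_t$ and $\tau>0$ put
\[
\Psi(z,\tau)=|z|^2+\sum_i\sigma_i-t\tau+(n+100)\log\tau.
\]
Then $\p_\tau^2\Psi=-\beta/\tau^2$, where
$\beta=n+100-\sum\tau^2|z_i|^2\sigma_i^{-3}\ge100$. The derivative $\p_\tau\Psi$
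decreases from $+\infty$ to $\rho-t<0$. So it has a unique zero $\tau(z)$, which
is smooth in $z$. Put $\vp(z)=\Psi(z,\tau(z))$.

With $x_i=\tau|z_i|$, the equation $\p_\tau\Psi=0$ reads
\[
\tau(t-\rho)=n+100-\sum(x_i-x_i^2/\sigma_i).
\]
Both $x_i-x_i^2/\sigma_i$ and $\sigma_i-x_i$ lie in $[0,1]$. This gives the first
two assertions of (i), and $\tau\ge50$.

Let $\nabla_i$ and $\Delta_i$ be the gradient and the Laplacian in the
$z_i$-plane. Implicit differentiation gives
\begin{gather*}
\nabla_i\vp=\Bigl(2+\frac{\tau^2}{\sigma_i}\Bigr)z_i,\qquad
\nabla_i\log\tau=\frac\tau\beta\,(1+\sigma_i^{-2})\,\frac{\tau z_i}{\sigma_i},\\
\Hess\vp=\Hess_z\Psi+\beta\,(d\log\tau)^2.
\end{gather*}
The form $\Hess_z\Psi$ is block diagonal, with eigenvalues $2+\tau^2\sigma_i^{-1}$
and $2+\tau^2\sigma_i^{-3}$ in the $z_i$-plane. Statement (ii) and the rest of
(i) follow.

Since $|\nabla_i\log\tau|\le2\tau/\beta$, the same formulas give
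\[
|\nabla_i\vp|^2\ge\tau^2(1-\sigma_i^{-2}),\qquad
2\Delta_i\vp\le\tau^2(4\sigma_i^{-1}+\tfrac1{10}).
\]
Hence
\[
|\nabla_i\vp|^2-2\Delta_i\vp\ge\tau^2(\tfrac9{10}-5\sigma_i^{-1})
\ge\tau^2(\tfrac12-C\sigma_i^{-3}).
\]
On the other hand, integration by parts gives
\begin{align*}
\|w\nabla_i\vp\|^2
&=(w\Delta_i\vp,w)+2\re(\nabla_iw,w\nabla_i\vp)\\
&\le(w\Delta_i\vp,w)+\tfrac12\|w\nabla_i\vp\|^2+2\|\nabla_iw\|^2.
\end{align*}
These two inequalities imply \eqref{poinc}. To get \eqref{grad}, apply the
unweighted identity $\int|\nabla w'|^2=4\sum_i\int|\bp_iw'|^2$ to
$w'=we^{-\vp/2}$.
\end{proof}

\section{The a priori estimate}

Let $D^*$ be the formal adjoint of $D^0$ for the real scalar product
$\re(\tau\,\cdot,\tau\,\cdot)$. The next lemma needs no assumption on $D^1D^0$.

\begin{lem}\label{apriori}
If $\ve$ is small enough, then for every $\ve$-pair and every
$r=(f,g)\in C^1(\Omega_t)$ with $\|\tau r\|<\infty$,
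\[
\|r\|\le C\bigl(\|D^*r\|+\|D^1r\|\bigr).
\]
\end{lem}

\begin{proof}
Let $\chi\in C_c^\infty(\R)$ equal $1$ on $[0,1]$. The functions $\chi(\tau/R)$
have compact support in $\Omega_t$. Their gradients are $O(\tau)$ and vanish
where $\tau<R$. Letting $R\to\infty$ and mollifying, we may assume that
$r\in C_c^\infty$. The same argument extends \eqref{grad} to all $w\in C^1$ with
$\|\tau w\|<\infty$.

For a constant complex vector field $Y$, let $Y^\dagger=-\bar Y+\bar Y\vp$ be its
adjoint for $(\cdot,\cdot)$. For two such fields $Y,Z$ and a matrix function $b$,
integration by parts gives
\begin{equation}\label{comm}
(bY^\dagger w,Z^\dagger w')-(bZw,Yw')
=\bigl(b\,(Z\bar Y\vp)w,w'\bigr)
+\bigl((\bar Yb)Zw+(Zb)Y^\dagger w,\,w'\bigr).
\end{equation}
Put $P^\dagger=\sum(\ell^i)^*\p_i^\dagger$ and
\begin{align*}
Q&=\Bigl\|\sum_k\bp_k^\dagger f_k+P^\dagger g\Bigr\|^2
+\sum_{i<k}\|\bp_if_k-\bp_kf_i\|^2+\sum_k\|\bp_kg-Pf_k\|^2+\|Kg\|^2,\\
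\Theta&=\|f\|^2+\|\tau g\|^2+\|\nabla g\|^2.
\end{align*}
Introduce the complex vector fields
\[
\xi^a=\sum_kf^a_k\,\p_k,\qquad\zeta^a=\sum_i\zeta^a_i\,\bp_i,
\quad\text{where }\zeta_i=(\ell^i)^*g,
\]
and the Hermitian form
$\HH(\xi,\zeta)=\sum_a\int\Hess\vp(\xi^a,\overline{\zeta^a})\,e^{-\vp}$. We expand
$Q$ into three groups of terms.

$1^\circ$. By \eqref{comm} with $b=1$, the terms quadratic in $f$ add up to
\[
\sum_{i,k}\|\bp_if_k\|^2+\sum_k\|Pf_k\|^2+\HH(\xi,\xi)\ \ge\ \HH(\xi,\xi).
\]

$2^\circ$. The mixed terms are
$2\re\sum_k\bigl[(\bp_k^\dagger f_k,P^\dagger g)-(Pf_k,\bp_kg)\bigr]$. Apply
\eqref{comm} with $b=\ell^i$, $Y=\bp_k$, $Z=\p_i$. In the last term of
\eqref{comm} move the derivatives from $f_k$ to $g$. The first and second
derivatives of $\ell^i$ are $O(\ve)$, so this term is at most
$C\ve\|f\|(\|\tau g\|+\|\nabla g\|)$ in modulus. Hence the mixed terms equal
$2\re\HH(\xi,\zeta)+O(\ve\Theta)$.

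$3^\circ$. The terms quadratic in $g$ are
$\|P^\dagger g\|^2+\|Kg\|^2+\|\bp g\|^2$. If $\ell=\ell_0$ and $\kappa=\kappa_0$,
then by \eqref{comm} they add up to
\[
\sum_a\sum_{i,k>c(a)}\|\p_ig^a_k\|^2+\|\bp g\|^2+\HH(\zeta,\zeta).
\]
By lemma~\ref{weight}(i), replacing $\ell_0,\kappa_0$ with $\ell,\kappa$ changes
both expressions by $O(\ve\Theta)$.

Adding the three groups, we obtain
\[
Q\ge\|\bp g\|^2+\sum_a\sum_{i>c(a)}\|\p_ig^a_i\|^2
+\HH(\xi+\zeta,\xi+\zeta)-C\ve\Theta.
\]
The fields $\p_i$ and $\bp_i$ are orthogonal, so lemma~\ref{weight}(ii) gives
\[
\HH(\xi+\zeta,\xi+\zeta)\ge\|f\|^2
+\tfrac12\sum_{a,i}\|\tau\sigma_i^{-3/2}\zeta^a_i\|^2+100\|T\|^2,
\qquad T^a=(\xi^a+\zeta^a)\log\tau.
\]
For $i>c(a)$ we have $\zeta^a_i=g^a_i+O(\ve|g|)$. Apply \eqref{poinc} to each
component $g^a_i$, with the same index $i$, and then apply \eqref{grad}. For
small $\ve$ this yields
\[
Q\ge C^{-1}\Theta+100\|T\|^2.
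\]
Finally, $D^*r=\sum\bp_k^\dagger f_k+P^\dagger g-2T+O(\ve|r|)$. Therefore
\[
Q\le3\|D^*r\|^2+12\|T\|^2+2\|D^1r\|^2+C\ve^2\|r\|^2.
\]
Since $\|r\|^2\le\Theta$, the lemma follows.
\end{proof}

\begin{proof}[Proof of proposition~\ref{linear}]
At first let $h\in C^{1,1/2}(\overline\Omega_t)$ be arbitrary, and put
\[
H=|h|_{1,t}+\eta^{-1}|D^1h|_{0,t}.
\]
Let $v=Sh$ be the unique minimizer of
$\|\tau(D^0v-h)\|^2+\eta\|\tau v\|^2$, where $D^0$ is taken on its maximal
domain. The operator $S$ is real linear. Put $r=D^0v-h$. Varying $v$ by test
functions, and then by multiples of $v$, we find
\begin{equation}\label{EL}
D^*r=-\eta v,\qquad
\|\tau r\|^2+\eta\|\tau v\|^2=-\re(r,\tau^2h)\le CH\|r\|.
\end{equation}
Since $\bp v\in L^2_{\rm loc}$, the first derivatives of $v$ are locally square
integrable. So $v$ is a weak solution of the strongly elliptic system
$D^*D^0v+\eta v=D^*h$, and is locally of class $C^{2,1/2}$.

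By \eqref{grad}, $\|\nabla v\|\le C(\|r\|+H+\|\tau v\|)$. Since
$D^1r=D^1D^0v-D^1h$, lemma~\ref{apriori} gives
\[
\|r\|\le C\eta(\|\tau v\|+H)+C\ve\|r\|.
\]
The last term is absorbed for small $\ve$. Then \eqref{EL} gives
$\|\tau v\|^2\le CH(\|\tau v\|+H)$. Hence
\[
\|\tau v\|\le CH,\qquad\|r\|\le C\eta H.
\]

We now use the interior Schauder estimates \cite[chapter~6]{Mo} on balls of
radius comparable to $\delta$. By lemma~\ref{weight}(i), the weight and the
coefficients of $D^*$ cost only a power of $\delta$. Apply the estimates first to
the second order system for $v$, and then to the first order system
\[
D^*r=-\eta v,\qquad D^1r=D^1D^0v-D^1h.
\]
The latter has injective symbol, so composing it with the adjoint of its
principal part gives a strongly elliptic system in divergence form. Indeed, for
$\ve=0$ the symbols of $D^0,D^1$ at a nonzero real covector form, for each $a$,
the beginning of the Koszul complex of a nonzero vector. Injectivity persists for
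small $\ve$. We obtain
\begin{equation}\label{S}
|Sh|_{2,t-\delta}\le C\delta^{-N}H,\qquad
|D^0Sh-h|_{1,t-\delta}\le C\delta^{-N}\eta H.
\end{equation}
In particular, $\delta=\frac12$ gives $|(Sh)(0)|\le CH$.

It remains to correct the value at the origin. For a constant $b\in\C^s$, the
quantity $H$ corresponding to $D^0b$ is at most $C\ve|b|$. So the function
$w_b=b-SD^0b$ satisfies
\[
|w_b(0)-b|\le C\ve|b|,\qquad|w_b|_{2,t-\delta}\le C\delta^{-N}|b|,\qquad
|D^0w_b|_{1,t-\delta}\le C\delta^{-N}\eta|b|.
\]
Now let $D^1h=0$. For small $\ve$ there is $b$ with $w_b(0)=(Sh)(0)$ and
$|b|\le C|h|_{1,t}$. By \eqref{S}, the function $v=Sh-w_b$ has the required
properties.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\chapter{Construction of a solution with a prescribed jet}

\begin{proof}[Proof of theorem~\ref{CK}]
Put $n=l$. Lift the given jet to an order $r>k$ so large that $\g_{r+1}$ is
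involutive over $\C$ at this jet. This is possible by (A). Pass to the system
\eqref{first}, with holomorphic coordinates $z$ on $L$ and with the lifted jet at
$z=0$, $u=0$. Subtracting a real linear function of $z$ from $u$, we may assume
that $A(0,0)=0$. We have to solve \eqref{first} with $u(0)=0$.

\medskip
$1^\circ$. \emph{The symbol is close to a monomial one.} We use the degeneration
to leading terms that is familiar from the theory of standard bases. Write
$p\in\Hom_\C(\C^n,\C^s)$ as $(p_1,\dots,p_n)$. Choose the coordinates so that
equality holds in \eqref{cartan} for $\gamma=\g(0,0)$. Put
\[
V_i=\{p_i\mid p\in\gamma_{[i-1]}\}\subset\C^s,\qquad
\gamma_0=V_1\times\dots\times V_n.
\]
We claim that $V_{i+1}\subset V_i$. Any $p\in\gamma_{[i]}$ equals $q(e_i,\cdot)$
for some $q\in(\gamma^{(1)})_{[i-1]}$. Then $q(e_{i+1},\cdot)$ belongs to
$\gamma_{[i-1]}$, and its $i$-th component is $p_{i+1}$. This proves the claim.

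So, in a suitable basis of $\C^s$ and for suitable integers $c(a)$,
\[
\gamma_0=\{p\mid p^a_i=0\text{ for }i>c(a)\},\qquad(\C^s)^n=\gamma_0\oplus W.
\]
Moreover,
\begin{equation}\label{dims}
\dim\gamma_0^{(1)}=\sum_a\frac{c(a)(c(a)+1)}2=\sum_ii\dim V_i
=\sum_{i=0}^{n-1}\dim\gamma_{[i]}=\dim\gamma^{(1)}.
\end{equation}
Take $\ve$ from proposition~\ref{linear} for these $n$, $s$, $c(a)$.

The substitution $z_i=\theta^iz_i'$ multiplies $p_i$ by $\theta^i$. Using a basis
of $\gamma$ adapted to the filtration $\gamma_{[i]}$, we see that the transformed
space tends to $\gamma_0$ as $\theta\to0$. So we may assume that $\g(z,u)$ is as
close to $\gamma_0$ as we wish for $(z,u)$ near the origin.

Let $\ell(z,u)p=\sum\ell^ip_i$ be the projection onto $W$ along $\g(z,u)$. It is
close to $\ell_0$. Consider the map
\[
S^2(\C^n)^*\otimes\C^s\to W^n,\qquad q\mapsto\Bigl(\sum_k\ell^kq_{ik}\Bigr)_i.
\]
Its kernel is $\g^{(1)}$. By (I) and \eqref{dims}, its rank is constant and is
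the same as for $\ell_0$. Therefore the orthogonal projection $\Pi(z,u)$ onto its
image is smooth and close to the projection $\Pi_0$ defined by $\ell_0$. Since
$K_0P_0=0$, we have $\kappa_0\Pi_0=0$. So $\kappa=\kappa_0(1-\Pi)$ is close to
$\kappa_0$, and
\begin{equation}\label{kl}
\sum_{i,k}\kappa^i\ell^kq_{ik}=0\quad\text{for all symmetric }q.
\end{equation}
Fix $\theta$ so that $\ell(0,0)$ and $\kappa(0,0)$ are within $\ve/2$ of $\ell_0$
and $\kappa_0$.

\medskip
$2^\circ$. \emph{The compatibility identity.} The system \eqref{first} is
$e(u)=0$, where $e(u)=(f,g)$ and
\[
f_k=\bp_ku-A(z,u)(\bp_k),\qquad
g=\sum_i\ell^i(z,u)\bigl(\p_iu-A(z,u)(\p_i)\bigr).
\]
For an arbitrary $u$, form $P$ and $K$ with the coefficients $\ell(z,u(z))$ and
$\kappa(z,u(z))$, and consider
\begin{equation}\label{tors}
\bigl((\bp_if_k-\bp_kf_i)_{i<k},\ (\bp_kg-Pf_k)_k,\ Kg\bigr).
\end{equation}
The second derivatives of $u$ cancel here; for the last component this is
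\eqref{kl}. So \eqref{tors} is a smooth function of $(z,u,du)$. By (II) it
vanishes where $e=0$. As $e$ is a surjective affine function of $du$, Hadamard's
lemma shows that \eqref{tors} equals $-B^1(z,u,du)\,e(u)$, with $B^1$ smooth and
real linear. Using this $B^1$ we obtain an operator $D^1_u$ such that
\begin{equation}\label{bianchi}
D^1_u\,e(u)=0\quad\text{for every }u\in C^2.
\end{equation}
Let $D^0_u$ be the linearization of $e$ at $u$. Differentiating \eqref{bianchi}
in the direction $v$, we get
\begin{equation}\label{DD}
D^1_uD^0_uv=-\Bigl(\frac d{d\sigma}\Big|_{\sigma=0}D^1_{u+\sigma v}\Bigr)e(u).
\end{equation}
The right side is of first order in $v$, and its coefficients are linear in
$e(u)$ and $\nabla e(u)$.

Now rescale by $z=\lambda z'$, $u=\lambda u'$, and drop the primes. The functions
$A,\ell,\kappa$ are then evaluated at $(\lambda z,\lambda u)$, and $B^1$ is
replaced by $\lambda B^1(\lambda z,\lambda u,du)$. For all small $\lambda$ the
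following statements hold whenever $1\le t\le2$ and $|u|_{2,t},|v|_{2,t}\le1$,
with constants independent of $\lambda$.
\begin{itemize}
\item The operators $(D^0_u,D^1_u)$ form an $\ve$-pair on $\Omega_t$.
\item By \eqref{DD}, the coefficients of $D^1_uD^0_u$ have norm
$|\cdot|_{0,t}\le\ve\,|e(u)|_{1,t}$.
\item By Taylor's formula, $|e(u+v)-e(u)-D^0_uv|_{1,t}\le C|v|_{2,t}^2$.
\item $|e(0)|_{1,2}\le C\lambda$.
\end{itemize}

\medskip
$3^\circ$. \emph{The iteration.} Put $t_\nu=1+2^{-\nu}$ and $u_0=0$. Suppose that
$|u_\nu|_{2,t_\nu}\le1$, $u_\nu(0)=0$ and
$\eta_\nu=|e(u_\nu)|_{1,t_\nu}\le1$. If $\eta_\nu=0$, we stop. Otherwise,
\eqref{bianchi} allows us to apply proposition~\ref{linear} with $h=-e(u_\nu)$,
$\eta=\eta_\nu$ and $\delta=2^{-\nu-1}$. Call the result $v_\nu$, and put
$u_{\nu+1}=u_\nu+v_\nu$. With fixed $C\ge1$ and $N$ we have
$|v_\nu|_{2,t_{\nu+1}}\le C2^{N\nu}\eta_\nu$ and, as long as this is at most $1$,
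\[
\eta_{\nu+1}\le C2^{N\nu}\eta_\nu^2.
\]
The numbers $b_\nu=C2^{N(\nu+1)}\eta_\nu$ thus satisfy $b_{\nu+1}\le b_\nu^2$ and
$|v_\nu|_{2,t_{\nu+1}}\le b_\nu$. Choose $\lambda$ so that $b_0\le\frac12$. Then
$b_\nu\le2^{-2^\nu}$ and $\sum b_\nu<1$, so the induction continues.

The sequence $u_\nu$ converges in $C^{2,1/2}(\overline\Omega_1)$ to a function $u$
with $e(u)=0$ and $u(0)=0$. Since $\bp_ku=A(z,u)(\bp_k)$ for all $k$, elliptic
regularity shows that $u$ is smooth.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\chapter{Formal and smooth equivalence of almost complex structures}

Let $l=m$, and let $P_k$ be the set of invertible jets in $J^k_{PH}$. We say that
$(L,x)$ and $(M,y)$ are \emph{equivalent to all orders} if every $P_k$ contains a
jet with source $x$ and target $y$. This holds, in particular, if the structures
are formally isomorphic at these points. Equivalence to all orders at a single
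pair of points does not detect flat perturbations \cite[Remark~2]{K1}, so we
assume it along a correspondence between $L$ and $M$.

\begin{theorem}\label{equiv}
Let $j_L$ and $j_M$ be smooth almost complex structures. Let $h:L\to M$ be a
homeomorphism such that $(L,x)$ and $(M,h(x))$ are equivalent to all orders for
every $x$. Then for all $x$ in an open dense set there is a germ of a
pseudoholomorphic diffeomorphism $(L,x)\to(M,h(x))$.

Moreover, for all $x$ in a residual set, every formal isomorphism
$(L,x)\to(M,h(x))$ agrees with a smooth one to any prescribed finite order.
\end{theorem}

\begin{proof}
$1^\circ$. \emph{Generic points.} For a point $y$ of $L$ or $M$, let $A_k(y)$ be
the space of $k$-jets at $y$ of vector fields $\xi$ such that the Lie derivative
of the almost complex structure along $\xi$ has zero $(k-1)$-jet at $y$. For
$i\le k$ let $A_{k,i}(y)$ be its image in the space of $i$-jets. The dimensions
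of $A_k$ and of the kernel of $A_k\to A_{k,i}$ are upper semicontinuous. So each
$\dim A_{k,i}$ is locally constant on an open dense set.

Let $C_k\subset P_k$ consist of the jets going from some $x$ to $h(x)$. This is a
locally compact space, and the source map $\pi:C_k\to L$ is onto. Choose a
countable family of compact sets $K\subset C_k$ that contains a base of
neighbourhoods of each point. The boundaries of the compact sets $\pi(K)$ are
nowhere dense.

Call $x$ \emph{generic} if it is ordinary, lies on none of these boundaries for
any $k$, and each $\dim A_{k,i}$ is constant near $x$ and near $h(x)$. The
generic points form a residual, hence dense, set. Fix one of them and put
$y=h(x)$. By the choice of $x$ we have:
\begin{itemize}
\item[$(*)$] if $\phi\in C_k$ and $\pi(\phi)=x$, then $\pi$ maps every
neighbourhood of $\phi$ in $C_k$ onto a neighbourhood of $x$.
\end{itemize}

\medskip
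$2^\circ$. \emph{Near such a jet $\phi$ the set $P_k$ is an equation.} A
$k$-frame $p$ of $L$ is the $k$-jet at $0$ of a local diffeomorphism
$\R^{2l}\to L$. Put $s_L(p)=[p^*j_L]^{k-1}_0$, and define $s_M(q)$ in the same way
for $k$-frames $q$ of $M$. The map $(p,q)\mapsto q\circ p^{-1}$ is a principal
bundle over the space of invertible $k$-jets. The preimage of $P_k$ is the fibre
product $\{s_L(p)=s_M(q)\}$.

Take a frame $p$ at $x$ and put $q=\phi\circ p$. The kernels of $ds_L$ and $ds_M$
are the spaces $A_k$. So $s_L$ and $s_M$ have constant rank near $p$ and $q$, and
are submersions onto germs of submanifolds $\Sigma_L$ and $\Sigma_M$. By $(*)$,
for every $p'$ near $p$ there is $q'$ near $q$ with $s_L(p')=s_M(q')$. The
converse also holds, since $h$ is a homeomorphism. Hence $\Sigma_L=\Sigma_M$.

It follows that the fibre product is a manifold near $(p,q)$, that its tangent
space is given by $ds_L=ds_M$, and that it projects submersively to the frames of
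$L$. So $P_k$ is an equation near $\phi$. The tangent spaces to its fibres over
$L$ are identified with the spaces $A_k$ at the target points.

If $[u]^{k+1}_{x'}\in P_{k+1}$, then $s_M([u]^k\circ p')-s_L(p')$ vanishes with
its first derivatives at frames $p'$ over $x'$. Therefore, over a neighbourhood
of $\phi$, the set $P_{k+1}$ is contained in the prolongation of $P_k$.

The projection $P_k\to J^i(L,M)$ has constant rank $2l+\dim A_{k,i}$ near $\phi$.
Its local image is therefore an equation $P_{k,i}\subset J^i_{PH}$.

\medskip
$3^\circ$. \emph{A formally integrable equation.} For fixed $i$ the spaces
$A_{k,i}(y)$ decrease with $k$, and so stabilize at some $A_{\infty,i}$. The maps
$A_{\infty,i}\to A_{\infty,i-1}$ are onto. Denote their kernels by $\gamma_i$.

Given $i\ge1$, choose $k>i$ with $A_{k,i}(y)=A_{\infty,i}$ and
$A_{k,i+1}(y)=A_{\infty,i+1}$. Take any $\phi\in C_{k+1}$ over $x$, and consider
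the equations $\E=P_{k,i}$ and $\E'=P_{k+1,i+1}$ near the projections of $\phi$.
By $2^\circ$, $\E'$ lies in the prolongation of $\E$, and $\E'\to\E$ is a
submersion. Identify $T_xL$ with $T_yM$ by $\phi$. Then the symbols of $\E$ and
$\E'$ at the marked points are $\gamma_i$ and $\gamma_{i+1}$. In particular,
$\gamma_{i+1}\subset\gamma_i^{(1)}$.

By (A), for every large $i$ the space $\gamma_i$ is involutive and
$\gamma_{i+1}=\gamma_i^{(1)}$. Fix such an $i$ and a basis giving equality in
\eqref{cartan}. At nearby points the symbol $\g$ of $\E$ satisfies
\[
\dim\gamma_{i+1}\le\dim\g^{(1)}\le\sum_b\dim\g_{[b]}
\le\sum_b\dim(\gamma_i)_{[b]}=\dim\gamma_{i+1}.
\]
The first inequality holds because $\E'$ lies in the prolongation of $\E$, and
the third holds by semicontinuity. Thus equality holds throughout. By (B), a
neighbourhood of the marked point in $\E$ is formally integrable.

By $(*)$, this neighbourhood contains a jet from $x'$ to $h(x')$ for every $x'$
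near $x$. Theorem~\ref{main} realizes each of these jets by a local
PH-diffeomorphism. So the first assertion holds near every generic point. For the
second assertion, take for $\phi$ the jet of the given formal isomorphism, with
$i$ as large as required.
\end{proof}

Taking $L=M$ and $h=\mathrm{id}$, we obtain the following.

\begin{cor}
At all points of a residual subset of a smooth almost complex manifold, the
formal automorphisms and the germs of smooth automorphisms fixing the point have
the same $k$-jets for every $k$. \qed
\end{cor}

For real analytic submanifolds of $\C^N$, an analogue of theorem~\ref{equiv} at
points in general position is proved in \cite{BRZ}. Counterexamples at special
points are derived in \cite{KS} from irregular singular differential equations.
The same kind of divergence shows that in theorem~\ref{equiv} the open dense set
cannot be replaced by $L$.

\begin{ex}
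On $\C^3$ consider, for $\epsilon=0,1$, the holomorphic forms
\[
\alpha_\epsilon=z_3\bigl(z_1^2\,dz_2-(z_2-\epsilon z_1)\,dz_1\bigr),\qquad
\omega_\epsilon=d\alpha_\epsilon.
\]
Up to sign, $\omega_\epsilon$ is the contraction of $dz_1\wedge dz_2\wedge dz_3$
with
\[
X_\epsilon=z_1^2\,\p_1+(z_2-\epsilon z_1)\,\p_2-(1+2z_1)z_3\,\p_3,
\]
and this field vanishes only at $z=0$. Let $j_\epsilon$ be the almost complex
structure on $\C^3\times\C$ whose $(1,0)$-forms are spanned by $dz_1,dz_2,dz_3$
and $\theta_\epsilon=dw+\bar\alpha_\epsilon$. Its coefficients are polynomials.
We claim that $j_0$ and $j_1$ are formally isomorphic at every point $(z,w)$, and
smoothly isomorphic there if and only if $z\ne0$.

Suppose that $F^*\omega_1=\omega_0$, where $F$ is a formal or convergent
biholomorphism fixing the point. Then $F^*\alpha_1=\alpha_0+d\chi$, with $\chi$
vanishing at the point. The map $(z,w)\mapsto(F(z),w-\overline{\chi(z)})$ pulls
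$\theta_1$ back to $\theta_0$, so it is an isomorphism. For $z\ne0$ a convergent
$F$ exists by Darboux's theorem. For $z=0$ take $F=(z_1,z_2+E(z_1),z_3)$, where
$E=\sum_{k\ge1}(k-1)!\,z_1^k$ is the unique formal solution of Euler's equation
\begin{equation}\label{euler}
z_1^2E'=E-z_1.
\end{equation}

Now let $u$ be a smooth isomorphism of the germs at a point with $z=0$. Where
$z\ne0$, the $(1,0)$-forms whose differentials have no $(0,2)$-part are exactly
the combinations of the $dz_i$. Hence $u$ preserves their span, and so covers a
biholomorphism $F$ of $(\C^3,0)$. Write $u^*\theta_1=a\theta_0+\sum b_i\,dz_i$.
The $(0,2)$-part of the differential gives $F^*\omega_1=\bar a\,\omega_0$. By
Hartogs' theorem, $F_*X_0$ is then a multiple of $X_1$ by a holomorphic unit.

The $z_1$-axis is invariant under $X_0$ and is tangent to the kernel of its
linear part. Its image under $F$ has the same properties for $X_1$. So this image
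is a graph over the $z_1$-axis, and its $z_2$-component is a convergent solution
of \eqref{euler}. This is impossible. \qed
\end{ex}

\begin{rk}
At $z=0$ the example has a formal PH-mapping whose 1-jet belongs to no smooth
PH-mapping, although every point is ordinary. So in theorem~\ref{main} formal
integrability cannot be weakened to the existence of a formal solution at each
point.
\end{rk}

\appendix
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\chapter{An elliptic formally integrable system without solutions}

The system below has a constant principal part. It is elliptic, and its
characteristic variety is, as a set, that of the Cauchy--Riemann equation. So
neither of these properties can replace the hypothesis on the symbol in
theorem~\ref{CK}.

\begin{theorem}\label{spencer}
On $\C^2$ with coordinates $(z,w)$ there are a square matrix differential
operator $B$ of order at most $10$ with smooth coefficients and a smooth vector
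function $f$ with the following property. The system
\begin{equation}\label{sys}
\p_{\bar w}u=0,\qquad\p_{\bar z}^{11}u+Bu=f,
\end{equation}
with its first equation prolonged to order $11$, is formally integrable, but has
no solution in any neighbourhood of the origin.
\end{theorem}

We need a compactly supported solution of an elliptic system with constant
principal part. Examples of this kind go back to Pli\'s \cite{P} and Cohen, see
\cite[\S13.6]{H2}. We give a direct construction of the version we use.

\begin{lem}\label{plis}
There are a nonzero $V\in C_c^\infty(\C,\C^s)$, for some $s$, and a matrix
differential operator $R$ of order at most $9$ with $C_c^\infty$ coefficients,
such that $\p_{\bar z}^{11}V=RV$.
\end{lem}

\begin{proof}
The Schwartz function
\[
y(x)=\int_\R e^{ix\xi-\xi^{12}/12}\,d\xi
\]
satisfies $y^{(11)}=xy$. For the probability measure proportional to
$e^{-\xi^{12}/12}d\xi$, the mean of $\xi^{12}$ is $1$, so the mean of $\xi^2$ is
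at most $1$. Hence $y(x)\ge y(0)/2>0$ for $|x|\le1$.

Write $z=e^{-t-i\theta}$ and $G(t)=-1/(3t^3)$. Let $\chi\in C_c^\infty(-2,2)$
satisfy $0\le\chi\le1$, with $\chi=1$ on $[-1,1]$. For all large integers $p$ put
$\lambda_p=\sqrt p$, $t_p=1/\lambda_p$, $x_p=\lambda_p^3(t-t_p)$, and
\[
\psi_p=\exp\bigl(G(t_p)+p^2(t-t_p+i\theta)\bigr)\,y(x_p)\,
\chi\bigl(x_p/\sqrt{\lambda_p}\bigr).
\]
On the support of $\psi_p$ we have $|t-t_p|\le2\lambda_p^{-5/2}$ and
$G''=O(\lambda_p^5)$. Since $G'(t_p)=p^2$, the modulus of the exponential factor
lies there between $e^{G(t)}$ and $Ce^{G(t)}$.

For an integer $K$, let $v$ be the vector with the $4K$ components
\[
v_{a,b}=\sum_{p\equiv a\ (\mathrm{mod}\ K)}\lambda_p^b\,\psi_p,
\qquad0\le a<K,\quad0\le b\le3.
\]
As $t\to+0$, each derivative of $v$ is $O(t^{-N}e^{G})$ for some $N$.

Fix a small $t>0$. For the indices $p$ that contribute at $t$, the number
$\lambda_pt$ is close to $1$. As $x_p=p^{3/2}t-p$, consecutive values of $x_p$ in
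this range differ by an amount between $\frac13$ and $\frac23$. One of them
satisfies $|x_p|\le\frac13$. Choose $K$ large, independently of $t$. By the decay
of $y$, the other terms in the same residue class then add up to at most
$|\psi_p|/2$ in modulus. Therefore $|v|\ge C^{-1}e^{G}$ for small $t>0$.

The operator $\p_t+i\p_\theta$ annihilates the exponential factor of $\psi_p$.
Hence
\[
(\p_t+i\p_\theta)^{11}\psi_p=(\lambda_p^{36}t-\lambda_p^{35})\psi_p
+(\text{terms containing derivatives of }\chi).
\]
In the last terms $|x_p|\ge\sqrt{\lambda_p}$, so $y$ and all its derivatives are
$O(t^\infty)$ there. Multiplication of $\psi_p$ by $\lambda_p^4=p^2$ is the
operator $-i\p_\theta$, and $36+b\le4\cdot9+3$. It follows that
\[
(\p_t+i\p_\theta)^{11}v=R_0v+O(t^\infty e^{G}),
\]
where $R_0$ is a matrix operator of order $9$ with coefficients affine in $t$.
The remainder estimate holds for all derivatives.

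Put $\vartheta=\bar z\p_{\bar z}=-\frac12(\p_t+i\p_\theta)$. Then
\[
\bar z^{11}\p_{\bar z}^{11}(\bar z^5v)
=\bar z^5\,\vartheta(\vartheta^2-1)(\vartheta^2-4)\cdots(\vartheta^2-25)\,v,
\]
and no term $\vartheta^{10}$ occurs. Extend $v$ by zero to $|z|\ge1$, and put
$V=(\chi_1\bar z^5v,\chi_2)$. Here $\chi_1$ is a cutoff equal to $1$ near the
unit circle and supported in a thin annulus. The function $\chi_2$ has compact
support in the open unit disc, and is positive at the points of the disc where
$\chi_1\ne1$.

Then $V$ is smooth, has no zeros in the open disc, and vanishes outside it. There
is an operator $R_1$ of order at most $9$ with $C_c^\infty$ coefficients such
that $r=\p_{\bar z}^{11}V-R_1V$ is $O(t^\infty e^G)$ with all derivatives. The
matrix $rV^*/|V|^2$ is smooth in the disc and flat at its boundary. Extend it by
zero and add it to $R_1$. This gives $R$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{spencer}]
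Take disjoint discs $\Delta_\nu\subset\C$ converging to $0$. By translation and
scaling, lemma~\ref{plis} gives $V_\nu\ne0$ and $R_\nu$, both supported in
$\Delta_\nu$, with $\p_{\bar z}^{11}V_\nu=R_\nu V_\nu$. Let $R_\nu^t$ be the
transpose of $R_\nu$ for the bilinear pairing $\int V\cdot u$. Put
\[
B=\Bigl(\sum_\nu k_\nu^{-1}R_\nu^t\Bigr)w\p_w,\qquad
f=\sum_\nu\ve_\nu\,\overline{V_\nu(z)}\,w^{k_\nu}.
\]
Choose first the integers $k_\nu$ increasing so fast, and then the numbers
$\ve_\nu>0$ decreasing so fast, that both series converge in $C^\infty$.

The operator $B$ commutes with $\p_{\bar w}$, and $\p_{\bar w}f=0$. So the
prolongations of \eqref{sys} say exactly the following. All derivatives of $u$
involving $\bar w$ vanish. Each remaining derivative that contains
$\p_{\bar z}^{11}$ is a given affine function of derivatives of lower order. The
other derivatives are free. Thus the system is formally integrable.

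Suppose that $u$ is a solution in a bidisc centred at the origin. By ellipticity
it is smooth. Expand it as $u=\sum u_k(z)w^k$. For large $\nu$ we get
\[
(\p_{\bar z}^{11}+R_\nu^t)\,u_{k_\nu}=\ve_\nu\overline{V_\nu}
\quad\text{on }\Delta_\nu.
\]
Pairing with $V_\nu$ gives
\[
\ve_\nu\int|V_\nu|^2=\int(-\p_{\bar z}^{11}V_\nu+R_\nu V_\nu)\cdot u_{k_\nu}=0,
\]
which is a contradiction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
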